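# The QR algorithm with Francis or Wilkinson shifts is not generally convergent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the QR algorithm with the Francis double shift fails to converge on an open set of real matrices and on an open set of complex matrices. The same holds for Wilkinson's shift and for Francis shifts of every degree. The proof constructs attracting cycles by adapting a Jacobian identity that Gu used for gradient methods. All computations can be checked by hand. The same identity shows that Ostrowski's two-sided Rayleigh quotient iteration converges almost everywhere for every diagonalizable complex matrix.

## 1. Introduction

Let $H_0$ be an unreduced upper Hessenberg matrix, meaning that no subdiagonal entry vanishes. The shifted QR algorithm is
$$\pi_k(H_k)=Q_kR_k,\qquad H_{k+1}=Q_k^*H_kQ_k .$$
There are two classical ways to choose $\pi_k$.

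* The **$m$-Francis shift** takes the characteristic polynomial of the trailing $m\times m$ block of $H_k$. The case $m=1$ is the Rayleigh shift, and $m=2$ is the Francis double shift.
* **Wilkinson's shift** takes $z-\theta$, where $\theta$ is the eigenvalue of the trailing $2\times2$ block closer to the last diagonal entry.

These iterations stall on certain special matrices, such as cyclic permutations. The question is whether they are *generally convergent*, that is, convergent for almost every matrix. Armentano, Beltrán, Bürgisser, Cucker and Shub [1, §1.1] write: "We do not know whether the Francis (double) shift algorithm converges generally on real or complex matrices".

**Previous results.**

* Wilkinson [14] proved that his shift always converges on symmetric matrices.
* On normal matrices, almost-everywhere convergence is due to Parlett [11] for the Rayleigh shift, and to Batterson [3] for the real double shift.
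* Batterson and Smillie [5] showed that the Rayleigh shift fails on open sets of *real* matrices.
* For the double shift, Batterson and Day [4] found classes with only linear convergence. Day [6] found an open set on which the EISPACK strategy fails to converge rapidly (see [2]). Day and Hwang [7] studied neutrally stable fixed points.
* Banks, Garza-Vargas and Srivastava [2] designed different shifts that converge rapidly, given a bound on the eigenvector condition number.

We answer the question negatively over both fields.

**Theorem 1.** *Put $n_0=4$ for Wilkinson's shift and $n_0=4m$ for the $m$-Francis shift, $m\ge1$. For every $n\ge n_0$ there are a real unreduced Hessenberg matrix $H_*$ of order $n$, a neighbourhood $U$ of $H_*$ among complex Hessenberg matrices, and $c>0$ with the following property. For every $H_0\in U$ and every $k\geq 0$, each of the last $n_0-1$ subdiagonal entries of $H_k$ has modulus at least $c$.*

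Since $H_*$ is real, this gives open sets of failure over both $\mathbb R$ and $\mathbb C$. It also gives open sets of dense inputs, because the usual reduction to Hessenberg form is continuous near $H_*$, up to an irrelevant diagonal unitary similarity.

To my knowledge, failure on an open set is new in every case except the real Rayleigh shift. The theorem concerns exact arithmetic, without the ad hoc exceptional shifts of library codes. I do not claim that $n_0$ is minimal.

**Method.** Gu [9] studies gradient methods whose step sizes come from Ritz values of a symmetric matrix. In logarithmic spectral coordinates, the derivative of his iteration is a low-rank perturbation of the identity, and Ritz orthogonality makes its determinant constant. Counting preimages then leads to almost-everywhere convergence.

We apply this calculation to nonnormal matrices. The derivative of the Rayleigh shift has a complex-linear part, which still obeys Gu's identity, and a conjugate-linear part, which we can control through the inner product. We use the second part to cancel the first. Attracting cycles have also been used to disprove general convergence of root finders, with computer assistance [8, 13].

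When there is no conjugate-linear part, Gu's mechanism gives convergence. Consider
$$\theta_k=\frac{y_k^TAx_k}{y_k^Tx_k},\qquad x_{k+1}=(A-\theta_k)^{-1}x_k .$$
With $y_{k+1}=(A^T-\theta_k)^{-1}y_k$, this is Ostrowski's two-sided iteration [10, 11]. With $y_k=y_0$ fixed, it is Newton's method for $Ax=\theta x$, $y_0^Tx=1$, up to normalization [12]. For general nonnormal matrices I know only of local convergence theorems for these methods.

**Theorem 2.** *Let $A\in\mathbb C^{n\times n}$ be diagonalizable and not scalar. For almost every $(x_0,y_0)\in\mathbb C^n\times\mathbb C^n$, both iterations are defined for all $k$. In each, $\theta_k$ converges to an eigenvalue and the direction of $x_k$ converges to a corresponding eigenvector.*

## 2. Reduction to a vector iteration

Inner products are conjugate-linear in the first argument. Suppose $x,Ax,\dots,A^{m-1}x$ are independent. The *Ritz polynomial* of degree $m$ is the monic polynomial $\pi$ with
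$$\langle p(A)x,\pi(A)x\rangle=0\qquad(\deg p<m).\tag{1}$$
The $m$-Francis strategy uses this $\pi$. Wilkinson's strategy uses $\pi=z-\theta$, where $\theta$ is the root of the quadratic Ritz polynomial closer to $\langle x,Ax\rangle/\|x\|^2$. On complex projective space define
$$T_A[x]=[\pi(A)^{-1}x].$$
Call $x$ *regular* if the required Krylov vectors are independent, $\pi(A)$ is invertible, and, in Wilkinson's case, one root is strictly closer. Regularity is an open condition in $(A,x)$, and $T_A[x]$ is jointly smooth where it holds.

We recall the standard link with QR. Take $A=H_0^T$ and $x=e_n$. The Krylov spaces are spanned by trailing coordinate vectors, so $\pi=\pi_0$. Transposing $\pi_0(H_0)=Q_0R_0$ gives $\pi_0(A)\overline{Q_0}e_n\in\mathbb Ce_n$. By induction, while the orbit is regular, $(H_k^T,[e_n])$ is unitarily equivalent to $(A,T_A^k[e_n])$.

Consequently, if $x_k$ is a unit vector representing $T_A^k[e_n]$, the product of the last $i$ subdiagonal entries of $H_k$ has modulus
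$$\operatorname{dist}\big(A^ix_k,\ \operatorname{span}(x_k,\dots,A^{i-1}x_k)\big).\tag{2}$$
Conversely, Gram–Schmidt turns any real matrix with a real cyclic vector into such a pair $(H_0^T,[e_n])$.

A *trap* for a real matrix $A$ is a compact set $K$ in complex projective space such that:

* $K$ consists of cyclic vectors and has a real interior point;
* $K,T_AK,T_A^2K,T_A^3K$ consist of regular points;
* $T_A^4K\subset\operatorname{int}K$.

**Lemma 3.** *If a real matrix $A$ of order $n_0$ has a trap, then Theorem 1 holds for the strategy in question.*

*Proof.* For $n>n_0$, let $A'=A\oplus D$, where $D$ is real diagonal with distinct entries outside the spectrum of $A$. Take them so large that $\|\pi(D)^{-1}\|\,\|\pi(A)\|<1/3$ for all shift polynomials arising on $\bigcup_{j<4}T_A^jK$. Put
$$K'=\{[x\oplus y]:[x]\in K,\ \|y\|\le\rho\|x\|\}.$$
For small $\rho>0$, compactness shows that the first four steps from $K'$ are regular. Each at least halves $\|y\|/\|x\|$, and together they send $[x]$ into $\operatorname{int}K$. Thus $T_{A'}^4K'\subset\operatorname{int}K'$. The first $n_0$ Krylov vectors remain independent along these steps. For $n=n_0$, take $A'=A$ and $K'=K$.

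Choose a real cyclic interior point of $K'$. After an orthogonal change of basis, it is $[e_n]$ and $A'=H_*^T$. The inclusion and the independence persist, uniformly, for all complex matrices near $A'$. Hence (2) is bounded below for $i=n_0-1$. Every entry of $H_k$ is bounded by $\|H_0\|$, so each factor is bounded below. ∎

## 3. Two tools

### Logarithmic coordinates

Let $\mathcal R=\mathbb C[z]/(\chi)$ with $\chi$ real, and give it an inner product that is real on real polynomials. Let $A$ be multiplication by $z$. This is a real matrix in a real orthonormal basis, and its cyclic vectors are the units of $\mathcal R$.

Near a real unit $x$, write points as $[e^\xi x]$ with $\xi\in\mathcal R/\mathbb C$. For a single shift $\theta$, the derivative of $T_A$ is
$$\xi\longmapsto \xi+\frac{F\xi}{z-\theta},\tag{3}$$
where $F$ is the real-linear derivative of the shift. Since $F$ commutes with conjugation,
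$$F(\xi+i\xi')=F^{+}\xi+iF^{-}\xi'\qquad(\xi,\xi'\text{ real})$$
for real functionals $F^\pm$. Thus (3) splits into two real systems, indexed by $s=\pm1$.

For the Rayleigh shift, differentiating (1) gives
$$\|x\|^2F^s\xi=\langle x,(z-\theta)\xi x\rangle+s\langle \xi x,(z-\theta)x\rangle.\tag{4}$$
In particular $F^s\big((z-\theta)^{-1}\big)=1+s\kappa$, where
$$\kappa=\langle (z-\theta)^{-1}x,(z-\theta)x\rangle/\|x\|^2 .$$
For symmetric matrices $\kappa=1$, which is Gu's identity. In general the two systems have determinants $2\pm\kappa$. We will make each determinant vanish at some step of a limiting cycle.

### Fast and slow variables

The next lemma is the standard Riccati decoupling of singular perturbation theory.

**Lemma 4.** *Let*
$$M(\delta)=\begin{pmatrix}M_{11}(\delta)&M_{12}(\delta)\\ \delta M_{21}(\delta)&I+\delta M_{22}(\delta)\end{pmatrix},$$
*where the $M_{ij}$ are continuous at $0$ and $M_{11}(0)$ has spectral radius less than one. For small $\delta$, the matrix $M(\delta)$ is similar to a block triangular matrix with diagonal blocks*
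$$M_{11}(0)+o(1)\quad\text{and}\quad I+\delta\big(M_{22}(\delta)+M_{21}(\delta)X_\delta\big),$$
*where $X_\delta\to X_0=(I-M_{11}(0))^{-1}M_{12}(0)$.*

*Proof.* The implicit function theorem gives a solution $X_\delta\to X_0$ of
$$M_{11}X+M_{12}=X\big(I+\delta(M_{22}+M_{21}X)\big).$$
Now change variables from $(u,y)$ to $(u-X_\delta y,y)$. ∎

We call the second diagonal block the *slow block*. Its first-order term $M_{22}(0)+M_{21}(0)X_0$ is computed by freezing $y$, putting $u$ at its equilibrium $X_0y$, and recording the increment of $y$.

## 4. A family of four-cycles

Fix real numbers $t_j$, indexed modulo $4$, and put $\theta_j=\varepsilon t_j$. Set
$$\Phi(z)=\prod_{j=0}^3(z-\theta_j),\qquad \chi=\Phi+1,\qquad x_0=1,\qquad x_{j+1}=\frac{x_j}{z-\theta_j}\quad(j\in\mathbb Z).$$
Then $x_0,\dots,x_3$ is a basis of $\mathcal R$, and
$$x_{j+4}=-x_j,\qquad zx_j=x_{j-1}+\theta_{j-1}x_j.\tag{5}$$
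We may prescribe any real positive definite Gram matrix on this basis. Write
$$G_{ij}=\langle x_i,x_j\rangle,\qquad N_j=G_{jj},\qquad \gamma_j=G_{j-1,j},\qquad C_j=G_{j,j+2}.$$
Here $N_j$ and $\gamma_j$ have period four, $C_{j+2}=-C_j$, and $G_{j,j+3}=-\gamma_j$. The ten free entries are the four $N_j$, the four $\gamma_j$, and $C_0,C_1$.

We will choose $G$, smoothly in $\varepsilon$, so that the shift at $x_j$ is $\theta_j$. The points $[x_j]$ then form a cycle. Let $F_j$ be the derivative of the shift at $x_j$.

Define polynomials $h_1,h_2,h_3$ by
$$\frac{\Phi(\theta)-\Phi(z)}{z-\theta}=h_1(z)+\theta h_2(z)+\theta^2h_3(z)-\theta^3 .$$
They form a basis of $\mathcal R/\mathbb C$, and $h_r=z^{-r}$ when $\varepsilon=0$. Modulo constants, with $\Theta=\sum_j\theta_j$,
$$\frac1{z-\theta_j}=h_1+\theta_jh_2+\theta_j^2h_3,\qquad h_2=-z^2+\Theta z,\qquad h_3=-z.\tag{6}$$
In the coordinates $\xi=uh_1+vh_2+wh_3$, step $j$ of (3) is exactly
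$$(u,v,w)\mapsto(u,v,w)+(F_j^s\xi)\,(1,\varepsilon t_j,\varepsilon^2t_j^2).\tag{7}$$

For each sign $s$, define vectors $a,b,c\in\mathbb R^4$ by the following limits as $\varepsilon\to0$:
$$a_j=\lim F_j^sh_1,\qquad c_j=\lim F_j^sh_3,\qquad
b_j=\begin{cases}\lim F_j^sh_2&\text{(Wilkinson)},\\ \lim\varepsilon^{-1}F_j^sh_2&\text{(Rayleigh)}.\end{cases}$$
They are computed in Sections 5 and 6. Suppose that
$$\Big|\prod_{j=0}^3(1+a_j)\Big|<1.\tag{8}$$
For $g\in\mathbb R^4$, the recurrence
$$u_{j+1}=(1+a_j)u_j+g_j\tag{9}$$
then has a unique solution of period four. Put $\hat g_j=u_{j+1}-u_j$ and
$$S^s=\begin{pmatrix}\sum t_j\hat b_j&\sum t_j\hat c_j\\ \sum t_j^2\hat b_j&\sum t_j^2\hat c_j\end{pmatrix}.$$

**Lemma 5.** *Suppose that for both signs $s$, condition (8) holds, $\det S^s>0$, and*
$$S^s_{11}<0\ \ \text{(Wilkinson)},\qquad\text{respectively}\qquad \operatorname{tr}S^s<0\ \ \text{(Rayleigh)}.$$
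*Then for small $\varepsilon>0$ the derivative of $T_A^4$ at $[x_0]$ has spectral radius less than one. Consequently $A$ has a trap.*

*Proof.* Apply Lemma 4 to the product of the four steps (7), with fast variable $u$. The limiting fast block is $\prod(1+a_j)$.

In Wilkinson's case take $\delta=\varepsilon$. With $(v,w)$ frozen, $u$ obeys (9) with $g=vb+wc$. On the periodic solution, $F_j^s\xi=v\hat b_j+w\hat c_j$. All increments of $w$ carry the factor $\varepsilon^2$, so the slow block is
$$I+\varepsilon\operatorname{diag}(1,\varepsilon)(S^s+o(1)).$$
The matrix $\operatorname{diag}(1,\varepsilon)(S^s+o(1))$ has trace $S^s_{11}+o(1)$ and determinant $\varepsilon(\det S^s+o(1))$. Its eigenvalues are therefore real, negative and bounded. Both slow multipliers lie in $(0,1)$.

In the Rayleigh case use the slow variables $(\varepsilon v,w)$ and take $\delta=\varepsilon^2$. The same computation gives the slow block $I+\varepsilon^2(S^s+o(1))$. The eigenvalues of $S^s$ have negative real parts, so this block has spectral radius less than one.

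A small closed ball around $[x_0]$, in a norm adapted to the derivative, is a trap. ∎

## 5. Wilkinson's shift

**The cycle.** First take $\varepsilon=0$. For $\beta$ near $2$ and small $\eta>0$, set
$$\mu=\eta(\beta^3,\beta^2,\beta,-1),\qquad N=(4,1,4,\beta^4),\qquad \gamma_j=\mu_jN_j,\qquad C_j=-\mu_j\mu_{j-1}N_j .$$
These values satisfy $C_{j+2}=-C_j$, and $G$ is positive definite for small $\eta$. The Rayleigh quotient of $x_j$ is $\mu_j$. The quadratic Ritz polynomial of $x_j$ is proportional to
$$D_j(\theta)=\det\big[\langle z^px_j,(z-\theta)z^qx_j\rangle\big]_{p,q=0,1}.$$
At $\varepsilon=0$,
$$\begin{aligned}D_j(\theta)&=(\gamma_j-\theta N_j)(\gamma_{j-1}-\theta N_{j-1})+(C_j+\theta\gamma_j)(N_{j-1}-\theta\gamma_j)\\&=(N_jN_{j-1}-\gamma_j^2)\,\theta(\theta-\mu_{j-1}).\end{aligned}\tag{10}$$
For $\beta>2$ we have $|\mu_j|<|\mu_j-\mu_{j-1}|$ for all $j$. So Wilkinson's rule strictly selects the simple root $0$.

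For small $\varepsilon$, keep $\gamma$ and $C$ fixed and solve the four equations $D_j(\theta_j)=0$ for $N_0,\dots,N_3$. At $\varepsilon=0$ they read $\gamma_j\gamma_{j-1}+C_jN_{j-1}=0$, with $C_j\ne0$. The implicit function theorem therefore applies, and the shift at $x_j$ is $\theta_j$.

**The derivative.** By continuity, $a,b,c$ can be computed at $\varepsilon=0$. There
$$D_j(0)=G_{j,j-1}G_{j-1,j-2}-G_{j,j-2}G_{j-1,j-1}.$$
Multiply $x_j$ by $1+\tau z^{-r}$, where $\bar\tau=s\tau$. To first order this changes $G_{pq}$ by $\tau(G_{p,q+r}+sG_{p+r,q})$. Hence it changes $D_j(0)$ by $\tau E_r$, where
$$\begin{aligned}E_1&=\gamma_{j-1}N_j+s\gamma_{j+2}N_{j-1}+O(\eta^3),\\
E_2&=-N_{j-1}(N_j-sN_{j+2})+O(\eta^2),\\
E_3&=-\gamma_{j+1}N_{j-1}-s\gamma_jN_{j+2}+O(\eta^3).\end{aligned}$$
By (10),
$$F_j^sh_r=-\frac{E_r}{D_j'(0)}=\frac{E_r}{N_j\gamma_{j-1}}\,(1+O(\eta^2)).$$
As $(\beta,\eta)\to(2,0)$ we have $N\to(4,1,4,16)$ and $\gamma/\eta\to(32,4,8,-16)$. Therefore
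$$\begin{aligned}(1+a_j)_j&\to(2-2s,\ 2-2s,\ 2+2s,\ 2+s/8),\\
32\eta\, b&\to(32-32s,\ 64s-4,\ 8s-8,\ s-16),\\
8c&\to(8+16s,\ -8-16s,\ 8-16s,\ s-8).\end{aligned}$$
The product in (8) tends to zero for both signs. The limiting periodic solutions of (9) are as follows.

| $s$ | $g$ | $(u_0,u_1,u_2,u_3)$ | $(\hat g_0,\hat g_1)$ |
|---|---|---|---|
| $+$ | $32\eta b=(0,60,0,-15)$ | $(495,0,60,240)$ | $(-495,60)$ |
| $+$ | $8c=(24,-24,-8,-7)$ | $(-228,24,-24,-104)$ | $(252,-48)$ |
| $-$ | $32\eta b=(64,-68,-16,-17)$ | $(-47,-124,-564,-16)$ | $(-77,-440)$ |
| $-$ | $8c=(-8,8,24,-9)$ | $(36,136,552,24)$ | $(100,416)$ |

Choose $t=(6,-1,0,0)$. For $s=+1$ and $s=-1$ respectively, $S^s\operatorname{diag}(32\eta,8)$ tends to
$$\begin{pmatrix}6&-1\\36&1\end{pmatrix}\begin{pmatrix}-495&252\\60&-48\end{pmatrix},\qquad
\begin{pmatrix}6&-1\\36&1\end{pmatrix}\begin{pmatrix}-77&100\\-440&416\end{pmatrix}.$$
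The upper left entries are $-3030$ and $-22$. The determinants are $42\cdot8640$ and $42\cdot11968$.

Fix $\beta>2$ and $\eta>0$ close enough to the limit that these signs and (8) persist. Lemmas 5 and 3 prove Theorem 1 for Wilkinson's shift.

## 6. The Rayleigh shift

For a parameter $\nu>2$, take
$$t=(5,0,-3,-5),\qquad N=(1,\nu,1,\nu),\qquad C=(0,2,0,-2),\qquad \gamma_j=(\theta_j-\theta_{j-1})N_j .$$
The Gram matrix is positive definite for small $\varepsilon$. By (5), the Rayleigh quotient of $x_j$ is $\theta_j$.

Up to $O(\varepsilon^2)$, relation (5) also gives
$$z^2x_j=x_{j-2}+(\theta_{j-1}+\theta_{j-2})x_{j-1},\qquad (z-\theta_j)z^2x_j=x_{j-3}+(\Theta-2\theta_j)x_{j-2}.$$
Substituting in (4), we obtain
$$\begin{aligned}N_jF_j^sh_1&=N_j+sC_{j-1}+O(\varepsilon),\\
N_jF_j^s(z)&=-C_j+sN_{j-1}+O(\varepsilon),\\
N_jF_j^s(z^2)&=(\theta_j-\theta_{j+1})N_{j+1}+2s\theta_{j-1}N_{j-1}\\&\qquad+\big(2\theta_j-\Theta+s(\theta_j-\theta_{j-1})\big)C_j+O(\varepsilon^2).\end{aligned}$$
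By (6), the limits $a,b,c$ exist, and
$$(1+a_j)_j=(2-2s,\ 2,\ 2+2s,\ 2),\qquad c_j=(C_j-sN_{j-1})/N_j .$$
The product in (8) is zero. For odd $j$ we have $b_j=O(1/\nu)$. For even $j$,
$$b_j=\nu\big(t_{j+1}-t_j-s(3+2t_{j-1})\big).$$
Thus, as $\nu\to\infty$,
$$b/\nu\to(-5+7s,\ 0,\ -2-3s,\ 0),\qquad c/\nu\to(-s,0,-s,0).$$

| $s$ | $g$ | $(u_0,u_1,u_2,u_3)$ | $\hat g$ |
|---|---|---|---|
| $+$ | $b/\nu=(2,0,-5,0)$ | $(22,2,4,11)$ | $(-20,2,7,11)$ |
| $+$ | $c/\nu=(-1,0,-1,0)$ | $(-18,-1,-2,-9)$ | $(17,-1,-7,-9)$ |
| $-$ | $b/\nu=(-12,0,1,0)$ | $(2,-4,-8,1)$ | $(-6,-4,9,1)$ |
| $-$ | $c/\nu=(1,0,1,0)$ | $(2,9,18,1)$ | $(7,9,-17,1)$ |

Hence
$$\frac{S^+}{\nu}\to\begin{pmatrix}-176&151\\-162&137\end{pmatrix},\qquad \frac{S^-}{\nu}\to\begin{pmatrix}-62&81\\-44&47\end{pmatrix}.$$
The traces are $-39$ and $-15$, and the determinants are $350$ and $650$. Take $\nu$ large and then $\varepsilon>0$ small. Lemmas 5 and 3 prove Theorem 1 for $m=1$.

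We need one more property of this cycle. Let $V_j=\|(z-\theta_j)x_j\|^2/\|x_j\|^2$.

**Lemma 6.** *For $\nu$ large and then $\varepsilon>0$ small, no real $\xi$ satisfies $F_j^+\xi=V_j$ for all $j$.*

*Proof.* Take $s=+1$. As $\varepsilon\to0$, the four vectors $(F_j^+h_1)_j$, $(\varepsilon^{-1}F_j^+h_2)_j$, $(F_j^+h_3)_j$ and $(V_j+F_j^+h_3)_j$ tend to $a$, $b$, $c$ and $(C_j/N_j)_j$. After rescaling, these tend as $\nu\to\infty$ to
$$(-1,1,3,1),\quad(2,0,-5,0),\quad(-1,0,-1,0),\quad(0,1,0,-1).$$
These four vectors are linearly independent, and independence is an open condition. ∎

## 7. Francis shifts of degree $m\ge2$

Fix the example of Section 6 and call its matrix $B$. We run $m$ copies of its cycle near the $m$-th roots of unity. The task is to stabilize the relative sizes of the copies.

Let $\omega=e^{2\pi i/m}$. For small real $\delta\ne0$, define $J$ by the binomial series and put
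$$J=(I+\delta B)^{1/m},\qquad A_\delta=\bigoplus_{k\in\mathbb Z/m}\omega^kJ .$$

**An exact cycle.** Write the Ritz polynomial of $y=(y_k)$ as $z^m-1-\delta q(z)$, with $\deg q<m$. Then (1) becomes
$$\sum_k\big\langle p(\omega^kJ)y_k,\ (B-q(\omega^kJ))y_k\big\rangle=0\qquad(\deg p<m).\tag{11}$$
Up to a common scalar, the iteration is $y_k\mapsto(B-q(\omega^kJ))^{-1}y_k$.

At $\delta=0$, the linear system (11) is nonsingular when all $y_k\ne0$. It says that $q(\omega^k)$ is the Rayleigh quotient of $y_k$ for $B$. So the iteration extends smoothly to $\delta=0$, where it consists of $m$ independent Rayleigh iterations.

If all $y_k=x_j$, then $q=\theta_j$ solves (11) for every $\delta$. For $p=1$ this is the definition of $\theta_j$. For $p=z^r$ with $0<r<m$, it follows from $\sum_k\omega^{-kr}=0$. Thus the points $[(x_j,\dots,x_j)]$ form a four-cycle.

**The linearization.** The iteration commutes with multiplication of the blocks by independent unimodular scalars. We pass to the quotient by these phases. Write $y_k=e^{\xi_k+\zeta_k}x_j$, with $\xi_k\in\operatorname{span}(z,z^2,z^3)$ and $\zeta_k\in\mathbb C$. Coordinates on the quotient are $\xi=(\xi_k)$ and $\ell=(2\operatorname{Re}\zeta_k)$, normalized by $\sum\ell_k=0$.

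At $\delta=0$, the derivative of the fourth iterate has the form $\begin{pmatrix}M&0\\ *&I\end{pmatrix}$. Here $M$ has spectral radius less than one, by Section 6. After the substitution $\xi=\delta u$, Lemma 4 applies. The slow block is $I+\delta(S+o(1))$, and we now compute $S$.

Differentiate (11) at $y_k=x_j$ in the direction $\ell$. Write $\dot q=\sum\dot q_rz^r$ and $\tilde\ell_r=\frac1m\sum_k\ell_k\omega^{-kr}$. Taking $p=z^r$ gives
$$\dot q_r\,\|J^rx_j\|^2=\tilde\ell_r\,\langle J^rx_j,(B-\theta_j)x_j\rangle .$$
We have $J^r=I+\delta\frac rmB+O(\delta^2)$ and $x_j\perp(B-\theta_j)x_j$. Therefore
$$\dot q(\omega^kJ)=\delta V_jL_k\,I+O(\delta^2),\qquad L_k=\sum_{r=1}^{m-1}\frac rm\,\tilde\ell_r\,\omega^{kr}.$$
Since $\ell$ is real, conjugating $L_k$ replaces $r/m$ by $1-r/m$. Since $\tilde\ell_0=0$, Fourier inversion gives
$$2\operatorname{Re}L_k=\ell_k.\tag{12}$$

Freeze $\ell$. To first order, the logarithmic variation $\xi_k+\zeta_k$ at step $j$ is $\delta\varphi_j$, where
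$$\varphi_{j+1}=\varphi_j+\frac{F_j\varphi_j+L_kV_j}{z-\theta_j}\quad\text{in }\mathcal R.\tag{13}$$
The equilibrium in Lemma 4 is the solution that has period four modulo constants. For that solution, $(S\ell)_k=2\operatorname{Re}(\varphi_4-\varphi_0)$, up to a constant independent of $k$.

Let $\psi_j$ be a real solution of
$$\psi_{j+1}=\psi_j+\frac{f_j}{z-\theta_j},\qquad f_j=F_j^+\psi_j+V_j,$$
that has period four modulo constants. It exists, and is unique up to an additive constant, because the Rayleigh cycle has no multiplier equal to one. Put $\sigma=\psi_4-\psi_0\in\mathbb R$. Taking real parts in (13) and using (12) yields
$$S=\sigma I .$$

We claim that $\sigma\ne0$. Otherwise $\sum_jf_j/(z-\theta_j)=0$ in $\mathcal R$. The $\theta_j$ are distinct, so the cubics $1/(z-\theta_j)=-\Phi(z)/(z-\theta_j)$ are linearly independent. Hence all $f_j$ vanish. Then $\psi_j=\psi_0$ and $F_j^+(-\psi_0)=V_j$ for all $j$, contradicting Lemma 6.

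Choose $\delta$ small with $\delta\sigma<0$. The cycle is then attracting in the quotient.

**The trap.** Take a small adapted closed ball in the quotient. Its preimage $K$ in $\mathbb P(\mathbb C^{4m})$ is compact, and $T_{A_\delta}^4K\subset\operatorname{int}K$. Its points are cyclic, because each $y_k$ is cyclic for $J$ and the blocks $\omega^kJ$ have disjoint spectra. The first four steps are regular by continuity.

The antiunitary involution $(y_k)\mapsto(\overline{y_{-k}})$ commutes with $A_\delta$ and fixes $(x_0,\dots,x_0)$. In an orthonormal basis of its fixed vectors, both $A_\delta$ and this interior point of $K$ are real. So $K$ is a trap, and Lemma 3 completes the proof of Theorem 1. ∎

**Remark.** Some real implementations modify the double shift when the two Ritz values are real. They also fail on an open set. For $m=2$, replace $A_\delta$ by $iA_\delta$, which does not change the vector iteration, and use the involution $(y_0,y_1)\mapsto(\overline{y_1},\overline{y_0})$. The Ritz values then stay near $\pm i$, so the modification is never invoked.

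## 8. Proof of Theorem 2

Let $\lambda_1,\dots,\lambda_r$ be the distinct eigenvalues of $A$, with spectral projectors $P_i$. Put $w_i=y^TP_ix$. The iterations induce the map
$$T(w)_i=\frac{w_i}{(\lambda_i-\theta)^\alpha},\qquad \theta=\frac{\sum\lambda_iw_i}{\sum w_i},$$
with $\alpha=2$ for Ostrowski's iteration and $\alpha=1$ for Newton's. The map $(x,y)\mapsto w$ is a submersion almost everywhere, so preimages of null sets are null. We may therefore work on $(\mathbb C^*)^r/\mathbb C^*$, with Lebesgue measure in the coordinates $\xi_i=\log w_i$.

**Volume.** This step follows Gu [9]. We have $d\theta(\xi)=\sum(\lambda_i-\theta)w_i\xi_i/\sum w_i$, which equals $1$ at $\xi_i=(\lambda_i-\theta)^{-1}$. So the complex Jacobian of $T$ is $1+\alpha$, and the real Jacobian is $(1+\alpha)^2$.

A preimage of $W$ is determined by a root $\theta$ of $\sum W_i(\lambda_i-\theta)^{\alpha+1}=0$. Thus almost every point has at most $1+\alpha$ preimages, and
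$$\operatorname{vol}(T^{-k}E)\le(1+\alpha)^{-k}\operatorname{vol}(E)\tag{14}$$
for every measurable set $E$. Breakdown occurs only on finitely many hyperplanes. By (14), almost every orbit is defined forever.

**Confinement.** Let $\Omega$ be the set where some $|w_i|$ exceeds $\Lambda$ times each of the others. There $|\theta-\lambda_i|=O(1/\Lambda)$. For large $\Lambda$, every ratio $|w_j/w_i|$ with $j\ne i$ at least halves at each step. So an orbit entering $\Omega$ satisfies $\theta_k\to\lambda_i$ and $[x_k]\to[P_ix_0]$.

Now consider an orbit that never enters $\Omega$. Normalize each step so that it multiplies $|w_i|$ by
$$\Big(\max_j|\lambda_j-\theta|\,\big/\,|\lambda_i-\theta|\Big)^\alpha .$$
All these factors are at least one. All but one are at most a constant $C$ depending only on the spectrum, because $\theta$ cannot be close to two eigenvalues.

The smallest modulus therefore never decreases. The new second-largest modulus is at most $C$ times the old largest. Outside $\Omega$, the new largest is then at most $C\Lambda$ times the old largest.

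So if $\log(\max|w_i|/\min|w_i|)\le L$ initially, it is at most $L+k\log(C\Lambda)$ after $k$ steps. This confines the $k$th iterate to a set of volume $O(k^{r-1})$. By (14), these initial points have measure $O\big(k^{r-1}(1+\alpha)^{-k}\big)$ for every $k$, and hence measure zero. A union over $L\in\mathbb N$ finishes the proof. ∎
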